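\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\gr{\operatorname{gr}}

\newtheorem{defn}{Definition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{algor}[defn]{Algorithm}
\newtheorem*{maintheorem}{Theorem}

\title{Sampling sign conditions over arbitrary real polynomials\\ in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ we give a probabilistic algorithm that takes $m$ arbitrary real polynomials of degree at most $d$ in $n$ variables and finds a point in the closure of each connected component of each of their sign conditions, using $O\big(\binom{m+n}{n}(d+1)^{(1+\eps)n}\big)$ arithmetic operations. This removes the regularity hypothesis from a theorem of Jeronimo, Perrucci and Sabia, and lowers its dependence on the B\'ezout number from quadratic to almost linear. For fixed $n$ the bound is optimal up to a factor $d^{\eps}$. We also find points inside all the components, with the same dependence on $d$.
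\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_m\in\R[x_1,\dots,x_n]$ have degrees at most $d$. A \emph{sign condition} $\sigma\in\{<,=,>\}^m$ defines the set $\{f_1\sigma_10,\dots,f_m\sigma_m0\}\subset\R^n$, its \emph{realization}, and is \emph{feasible} if this set is not empty. \emph{Closed} sign conditions are defined in the same way with $\le,=,\ge$. We call the connected components of the realizations of the sign conditions the \emph{cells} of the family. Many decision and elimination procedures over the reals rest on computing sample points for the cells. For $m\ge n$ there are at most $(O(md/n))^n$ cells \cite{PR93}, and $\binom mn d^n$ of them are single points when each $f_j$ is a product of $d$ generic affine forms. It is natural to ask whether the cells can be sampled at a cost close to their number.

After the work of Tarski \cite{Tarski51} and the doubly exponential algorithm of Collins \cite{Collins75}, the critical point method led to singly exponential algorithms \cite{GV88,Renegar92,BaPoRo96}. The deterministic algorithm of Basu, Pollack and Roy samples all cells with $m^{n+1}d^{O(n)}$ operations \cite[Theorem 13.22]{BPR}. Small explicit exponents were reached by probabilistic methods, first for smooth varieties \cite{BGHM97,SafSch03,BGHP05}.

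The work closest to ours is that of Jeronimo, Perrucci and Sabia \cite{JPS}. Assume that the gradients of the $f_j$ vanishing at any point of $\C^n$ are linearly independent. From a straight-line program of length $L$, they compute a finite set meeting the closure of every cell with
\begin{equation}\label{eq:JPS}
\widetilde O\Big(L\sum_{s=1}^{\min\{m,n\}}\binom ms\binom{n-1}{s-1}^2d^{2n}\Big)
\end{equation}
operations. For arbitrary polynomials and even $d$ they treat the closed sign conditions, with an additional factor $2^s$ and with $L+d$ in place of $L$. They dispense with the assumption on the gradients when $n=2$ or $m=1$, and leave the general case open. Later, Le and Safey El Din \cite{LeS22} sampled the open cells of an arbitrary family over $\Q$ with $\widetilde O\big(\binom{n+d}{n}m^{n+1}8^nd^{2n+1}\big)$ arithmetic operations. Bit complexity bounds are known for smooth varieties \cite{EGS23} and for the complement of a smooth hypersurface \cite{BGS26}. All these explicit bounds are at least quadratic in the B\'ezout number of the critical point systems, as are the bounds for the underlying solvers (see \cite{GLS01,HL21}).

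In this paper we remove the regularity assumption and make the cost almost linear in the B\'ezout number. Our algorithms proceed as follows. We cover $\R^n$ by $n+1$ random projective images of the positive orthant. For each subset of at most $n$ polynomials, we deform the Lagrange system of a logarithmic objective function, with a parameter $t$, in such a way that the solutions are explicit at $t=0$. We show that the limits of the solutions at $t=\infty$ meet the closure of every cell. If a system has $D$ solutions, the usual way to reach these limits is to expand all of them at $t=0$ to order about $D$, which costs $D^2$. We expand them only to order $D^{\eps}$. This suffices because, after each multiplication, the order of the pole of a function at $t=0$ can be lowered again without changing its first terms at $t=\infty$.

Our main results are the following (Theorems \ref{thm:closure} and \ref{thm:inside}).

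\begin{maintheorem}
Let $\K$ be an effective subfield of $\R$ and let $\eps>0$. There are probabilistic algorithms that, given arbitrary polynomials $f_1,\dots,f_m\in\K[x_1,\dots,x_n]$ of degrees at most $d$ in dense form, compute geometric resolutions of:
\begin{itemize}
\item a finite set meeting the closure of every cell, with
$$O\Big(\binom{m+n}{n}(d+1)^{(1+\eps)n}\Big)$$
operations in $\K$;
\item a finite set meeting every cell, with
$$O\Big(\binom{3m+n+1}{n+1}(d+1)^{(1+\eps)n}\Big)$$
operations in $\K$. If the coefficients are integers, the binomial coefficient can be replaced by $\binom{3m+n}{n}$.
\end{itemize}
The implied constants depend only on $\eps$. For an input given by a straight-line program of length $L$, add $O(L(d+1)^n)$ operations.
\end{maintheorem}

A connected component of the realization of a closed sign condition contains the closure of a cell. Thus the first item performs both tasks in the main theorem of \cite{JPS}. Since $\sum_s\binom ms\binom ns=\binom{m+n}n$, its bound is smaller than \eqref{eq:JPS} by a factor exponential in $n$ for every $d\ge2$, as soon as $\eps\le1/4$. For fixed $n$ it becomes $O(m^nd^{n+\eps})$, and the output may need $\binom mnd^n$ points. So the exponents of both $m$ and $d$ are optimal, up to $\eps$. For integer coefficients the same is true of the second item.

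Some questions remain open. For general $\K$, the second item is a factor $m$ away from the lower bound. The list of feasible sign conditions can be derived from the sample points (Theorem \ref{thm:list}), but that step is almost linear in the B\'ezout number only for small $m$, and is quadratic in general. Finally, we count arithmetic operations and make no claim about bit complexity or practical efficiency.

Several ingredients come from earlier work. Deforming Lagrange systems from initial systems built on Cauchy matrices is the approach of \cite{JPS}, and perturbations of higher degree appear in \cite{Renegar92,BaPoRo96}. Lemma \ref{lem:isotropic} adapts a classical argument on limits of logarithmic differentials \cite{Kashiwara76,Ginsburg86}, and Lemma \ref{lem:barrier} is a barrier argument in the sense of \cite{FM68}. The reduction of composition to multivariate multipoint evaluation follows Kedlaya and Umans \cite{KU11}. We obtain power sums by transposition, as Shoup does \cite{Shoup94}, and our reduction of poles is analogous to Montgomery's modular reduction \cite{Montgomery85}.

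Section \ref{sec:prelim} fixes the notation. Section \ref{sec:general} introduces the deformation and proves its geometric properties. Section \ref{sec:solver} computes its limit points, and Section \ref{sec:main} contains the main algorithms.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We assume $m,n,d\ge1$. We write $\cO=\R_{>0}^N$ for the open orthant and $\overline C$ for the Euclidean closure of a set $C$. The cells of a family \emph{in $\cO$} are the connected components of the intersections of its realizations with $\cO$. For a non-Archimedean absolute value, $\|v\|$ is the maximum of the absolute values of the coordinates of $v$. The symbol $\widetilde O$ hides polylogarithmic factors. We set
$$\gamma=\lceil d/n\rceil,\qquad \kappa=\lceil d/\gamma\rceil+1,\qquad e=\kappa\gamma,\qquad \bar d=e-\gamma .$$
Since $e\le d+2\gamma-1\le(d+1)(1+2/n)$, we have
\begin{equation}\label{eq:e}
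2\le\kappa\le n+1,\qquad d\le\bar d<e,\qquad e^n\le 8(d+1)^n .
\end{equation}

\subsection{Algorithms and complexity}

The cost of an algorithm is its number of arithmetic operations and comparisons in $\K$. Our algorithms draw random integers from a set $\{1,\dots,B\}$, and their output is correct with probability at least $3/4$. Any smaller probability of error can be obtained by enlarging $B$.

Multiplication, division, gcd, modular inversion, Taylor shift, multipoint evaluation and interpolation of univariate polynomials have quasi-linear cost, and so has the passage between power sums and coefficients (see \cite{vzG}). Working one variable at a time, the same holds for evaluation and interpolation on product grids. In particular, a straight-line program of length $L$ for $f_1,\dots,f_m$ yields their dense forms with $O(L(d+1)^n)+\widetilde O(m(d+1)^n)$ operations. From now on the input is dense. We also use the theorem of Baur and Strassen \cite{BS83}: all first partial derivatives of a function computed by a straight-line program of length $L$ can be computed with $O(L)$ operations.

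\subsection{Geometric resolutions}

A \emph{geometric resolution} of a finite set $Z\subset\C^N$ consists of a linear form $\alpha\cdot x$ that is injective on $Z$, the polynomial $q=\prod_{z\in Z}(U-\alpha\cdot z)\in\K[U]$, and $v_1,\dots,v_N\in\K[U]$ of smaller degree with $z_k=v_k(\alpha\cdot z)$ for all $z\in Z$. A form with random coefficients in $\{1,\dots,B\}$ fails to be injective with probability at most $(\#Z)^2/B$. The next fact is standard \cite{Rouillier99}.

\begin{lemma}\label{lem:rur}
Let $z^{(1)},\dots,z^{(D)}\in\C^N$, possibly with repetitions, and let $\alpha\cdot x$ separate the distinct points. Suppose that the sums $\sum_i(\alpha\cdot z^{(i)})^\nu$ and $\sum_iz^{(i)}_k(\alpha\cdot z^{(i)})^\nu$, for $0\le\nu\le D$ and $1\le k\le N$, lie in $\K$ and are known. Then a geometric resolution of the set of these points can be computed with $\widetilde O(ND)$ operations.
\end{lemma}

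\begin{proof}
The first sums give $\prod_i(U-\alpha\cdot z^{(i)})$, and $q$ is its square-free part. Expansion in $1/U$ gives the polynomials $q\sum_i1/(U-\alpha\cdot z^{(i)})$ and $q\sum_iz_k^{(i)}/(U-\alpha\cdot z^{(i)})$. Then $v_k$ is the quotient of the second by the first modulo $q$.
\end{proof}

\section{General approach}\label{sec:general}

\subsection{The deformation}

We work in $N=n$ or $N=n+1$ variables. The second case is needed only in Section \ref{sec:inside}. Put
$$e_1=\dots=e_n=e,\qquad e_{n+1}=\kappa,\qquad y_k=x_k^{e_k},\qquad \phi=y_1+\dots+y_N .$$
The data are polynomials
$$H_j=H_j'(X_0,\dots,X_n)+\tau_jX_{n+1}^{\kappa-1}\qquad(1\le j\le M),$$
where $H_j'$ is a form of degree $\bar d$ over $\K$, possibly zero, and $\tau_j\in\{0,1,-1\}$. If $N=n$, all $\tau_j$ are zero. When $X_{n+1}$ is given weight $\gamma$, each $H_j$ is homogeneous of degree $\bar d$. Let $\K_0$ be the field generated over $\Q$ by the coefficients of the $H_j$.

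A \emph{parameter} is a vector $p=(a,b,c,u)\in\R^N\times\R^n\times\R^M\times\R_{>0}^N$. It determines
\begin{gather*}
h_j=H_j\Big(1-\sum_{k=1}^nb_kx_k,\ a_1x_1,\dots,a_Nx_N\Big),\qquad g_j=1+\sum_{k=1}^N\frac{y_k}{j+k},\\
F_j=g_j+tc_jh_j,\qquad \Phi_u=\sum_{k=1}^N(u_k\log y_k-y_k).
\end{gather*}
Let $S\subset\{1,\dots,M\}$ have $s\le N$ elements. The Lagrange conditions $d\Phi_u=\sum_{j\in S}\lambda_j\,d_xF_j$ on $\{F_j=0,\ j\in S\}$ form the system
\begin{equation}\label{eq:system}
\left\{\begin{array}{ll}
g_j+tc_jh_j=0&(j\in S),\\[2mm]
\displaystyle y_k\Big(1+\sum_{j\in S}\frac{\lambda_j}{j+k}\Big)+\frac{\omega_k}{e_k}=u_k&(1\le k\le N),
\end{array}\right.
\end{equation}
where $\omega_k=t\sum_{j\in S}\lambda_jc_jx_k\,\partial h_j/\partial x_k$. Every solution has $x_k\ne0$ for all $k$, because $u_k\neq0$. We put
$$D=\binom Ns e_1\cdots e_N .$$

In the next two lemmas, $|\cdot|$ is a non-Archimedean absolute value, trivial on $\K_0$, on a field containing $\K_0$.

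\begin{lemma}\label{lem:cauchy}
Let $A$ be the matrix $(1/(j+k))_{j\in S,\,1\le k\le N}$, bordered by a row of ones or by a column of ones. For every row vector $\lambda$ and column vector $y$,
$$\max_{j,k}\big\{|\lambda_j(Ay)_j|,\ |y_k(\lambda A)_k|\big\}=\|\lambda\|\,\|y\| .$$
Any one term may be left out of the maximum.
\end{lemma}

\begin{proof}
A nonzero function $\lambda_0+\sum_{j\in J}\lambda_j/(T+j)$ has at most $\#J$ zeros, and fewer if $\lambda_0=0$. Hence every square submatrix of $A$ is invertible. Scale so that $\|\lambda\|=\|y\|=1$ and pass to the residue field. If all the products vanished there, the submatrix of $A$ indexed by the supports of $\lambda$ and $y$ would have nonzero left and right kernels. This is impossible, since it has maximal rank. The last assertion follows from $\sum_j\lambda_j(Ay)_j=\sum_ky_k(\lambda A)_k$.
\end{proof}

\begin{lemma}\label{lem:bounds}
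Let $p,t,x,\lambda$ have coordinates in the valued field and satisfy \eqref{eq:system}.
\begin{enumerate}
\item[(a)] $\|y\|\le\max\{1,|t|\}^{\kappa}\max\{1,\|p\|\}^{\kappa e}$.
\item[(b)] If $|t|<1$ and $\|p\|\le1$, then $\|\lambda\|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\max\{1,\|\lambda\|\}$ and $P=\max\{1,\|p\|\}$.

(a) We may assume $\|y\|>1$. The monomials of $h_j$ have weighted degree at most $\bar d=e(1-1/\kappa)$. So $|c_jh_j|$ and $|c_jx_k\partial h_j/\partial x_k|$ are at most $P^e\|y\|^{1-1/\kappa}$. Apply Lemma \ref{lem:cauchy} with a row of ones and $\lambda_0=1$, leaving out the term of that row. The other terms are $\lambda_j(g_j-1)$ and $u_k-\omega_k/e_k$. Hence
$$\Lambda\|y\|\le\max\{\Lambda,\ P,\ \Lambda|t|P^e\|y\|^{1-1/\kappa}\},$$
which gives (a).

(b) By (a), $\|y\|\le1$. Suppose $\Lambda>1$. Apply Lemma \ref{lem:cauchy} with a column of ones and $y_0=1$, leaving out the term of that column. The other terms are $-t\lambda_jc_jh_j$ and $u_k-y_k-\omega_k/e_k$. All have absolute value less than $\Lambda$, a contradiction.
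\end{proof}

\subsection{Initial systems and branches}

Since the $u_k$ are positive, there are distinct real numbers $\rho_i>1$ with
\begin{equation}\label{eq:rho}
1+\sum_{k=1}^N\frac{u_k}{T+k}=\prod_{k=1}^N\frac{T+\rho_k}{T+k}.
\end{equation}
Conversely, if $k<\rho_k<k+1$ for all $k$, then \eqref{eq:rho} defines positive numbers $u_k$, which are polynomials of degree $N$ in $\rho$. Let $Y(T)$ be the monic polynomial of degree $N$ defined by
$$1+\sum_{k=1}^N\frac{y_k}{T+k}=\frac{Y(T)}{\prod_k(T+k)} .$$

\begin{lemma}\label{lem:start}
At $t=0$, system \eqref{eq:system} has one solution $(y(J),\lambda(J))$ in the unknowns $(y,\lambda)$ for each $J\subset\{1,\dots,N\}$ with $\#J=N-s$, and no others. This solution is nonsingular, is rational if $\rho$ is, and satisfies
$$Y(T)=\prod_{j\in S}(T-j)\prod_{i\in J}(T+\rho_i).$$
Consequently there are $D$ solutions in the unknowns $(x,\lambda)$, all nonsingular.
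\end{lemma}

\begin{proof}
Write $1-\sum_{j\in S}\lambda_j/(T-j)=Q(T)/\prod_{j\in S}(T-j)$, with $Q$ monic of degree $s$. The coefficients of $Y$ and $Q$ are affine coordinates for $(y,\lambda)$. The first group of equations says that $Y=Y_1\prod_{j\in S}(T-j)$ for some $Y_1$. The second then says that $Y_1Q/\prod_k(T+k)$ has residue $u_k$ at $-k$ for all $k$, that is, $Y_1Q=\prod_i(T+\rho_i)$. This gives the solutions. They are nonsingular because $Y_1$ and $Q$ are coprime. Finally $y_k(J)\ne0$, so the equations $x_k^{e_k}=y_k(J)$ have simple roots.
\end{proof}

By Hensel's lemma these solutions lift uniquely to $D$ solutions in $\C[[t]]$. By Lemma \ref{lem:bounds}, every solution in Puiseux series in $t$ is bounded, and hence is one of these lifts. So \eqref{eq:system} has exactly $D$ solutions over the algebraic closure of $\C(t)$. We call them the \emph{branches}. By Lemma \ref{lem:bounds}(a), their $x$-coordinates are integral over $\C[t]$.

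\begin{lemma}\label{lem:chi}
There are polynomials $\chi\in\K_0[p,t,U,\alpha]$ and $\Theta\in\K_0[p,t,U]$, of degree at most $\kappa eD$ in $p$, such that for every parameter $p$
$$\chi=\prod_\xi\big(U-\alpha\cdot x(\xi)\big),\qquad\Theta=\prod_\xi\big(U-\phi(\xi)\big),$$
where $\xi$ runs over the branches.
\end{lemma}

\begin{proof}
Suppose first that the coordinates of $p$ are algebraically independent over $\K_0$. The coefficients of both products then lie in $\K_0(p,t)$, and are rational functions that do not depend on the choice of such a $p$. Apply Lemma \ref{lem:bounds}(a) to the absolute values attached to the irreducible elements of $\K_0[p,t]$: these functions are polynomials. Apply it to the absolute value attached to the degree in $p$: the degree bound follows. Such parameters are dense, and the coefficients of the Hensel lifts vary continuously with $p$. So the identities hold for all parameters.
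\end{proof}

\subsection{Asymptotic behavior}

We now view the branches as Puiseux series in $1/t$, with an absolute value that is trivial on $\C$ and satisfies $|t|>1$. A branch is \emph{bounded} if $\|x\|\le1$. Let $\cL_S\subset\C^N$ be the set of limits, as $t\to\infty$, of the $x$-coordinates of the bounded branches.

Let $\chi^*(p,U,\alpha)$ be the leading coefficient of $\chi$ with respect to $t$. Suppose that it does not vanish identically at a parameter $p$. It is then the product of the forms $U-\alpha\cdot\lim x(\xi)$ for the bounded branches, and of nonzero linear forms in $\alpha$ for the others. Thus its degree in $U$ is the number of bounded branches, and
\begin{equation}\label{eq:member}
z\in\cL_S\iff\chi^*(p,\alpha\cdot z,\alpha)=0\ \text{ identically in }\alpha .
\end{equation}

\begin{defn}\label{def:good}
A parameter $p$ is \emph{good} for $S$ if specialization at $p$ lowers neither the degree of $\chi^*$ in $U$, nor the degree in $t$ of any coefficient of $\Theta$ with respect to $U$. Here the zero polynomial has degree $-\infty$.
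\end{defn}

By Lemma \ref{lem:chi}, the parameters that are not good lie in a hypersurface of degree at most $\kappa eD(D+1)$. The next proposition will let the algorithm discard the unbounded branches.

\begin{proposition}\label{prop:slopes}
If $p$ is good for $S$, every unbounded branch satisfies $|\phi|=|t|^\kappa$ or $|\phi|=|t|$.
\end{proposition}

\begin{proof}
The number of unbounded branches and the Newton polygon of $\Theta$ at $t=\infty$ are the same for all good parameters, and $|\phi|>1$ is possible only on unbounded branches. So we may assume that the coordinates of $p$ are algebraically independent over $\K_0$.

The partial derivatives with respect to these coordinates extend to $\K_0$-derivations of $\C$, which act coefficientwise on Puiseux series. Let $\partial$ be a $\C$-linear combination of these derivations and of $t\,d/dt$. Then $|\partial f|\le|f|$ for every series $f$. Fix an unbounded branch. Apply $\partial$ to $F_j=0$, multiply by $\lambda_j$, add over $j\in S$ and use the Lagrange conditions. We get
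\begin{equation}\label{eq:envelope}
\sum_{j\in S}\lambda_jF_j^\partial=\partial\phi-\sum_ku_k\frac{\partial y_k}{y_k},
\end{equation}
where $F_j^\partial$ is obtained by applying $\partial$ to the coefficients of $F_j\in\C[t][x]$. The right-hand side has absolute value at most $R=\max\{1,|\phi|\}$.

Let $\omega_0=t\sum_{j\in S}\lambda_jc_j\,\partial H_j/\partial X_0$, evaluated at the same arguments as $H_j$ in the definition of $h_j$. Take for $\partial$, in turn, $c_j\partial_{c_j}$, then $a_k\partial_{a_k}+b_k\partial_{b_k}$ (just $a_k\partial_{a_k}$ if $k=n+1$), and then $\partial_{b_k}$. We obtain
\begin{equation}\label{eq:three}
|\lambda_jg_j|\le R\quad(j\in S),\qquad|\omega_k|\le R\quad(1\le k\le N),\qquad|x_k\omega_0|\le R\quad(1\le k\le n).
\end{equation}
Lemma \ref{lem:cauchy}, used as in the proof of Lemma \ref{lem:bounds}(a), now gives $\Lambda\|y\|\le\max\{\Lambda,R\}$, where $\Lambda=\max\{1,\|\lambda\|\}$. Since $\|y\|>1$ and $R\le\|y\|$, it follows that
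$$\|\lambda\|\le1,\qquad R=|\phi|=\|y\| .$$

Write $O(1)$ for a series of absolute value at most $1$, and put $G=\sum_{j\in S}\lambda_jg_j$. Taking $\partial=t\,d/dt$ in \eqref{eq:envelope} gives $G=-t\phi'+O(1)$. Adding the second group of equations in \eqref{eq:system} gives $\phi+G+\sum_k\omega_k/e_k=O(1)$. Hence
\begin{equation}\label{eq:sum}
\phi-t\phi'+\sum_{k=1}^N\frac{\omega_k}{e_k}=O(1).
\end{equation}
Euler's identity for the $H_j$ gives $e\sum_k\omega_k/e_k=-\bar dG-\omega_0$. Therefore
\begin{equation}\label{eq:euler}
\phi-\frac{t\phi'}\kappa=\frac{\omega_0}e+O(1).
\end{equation}

If $|x_k|>1$ for some $k\le n$, then $|\omega_0|<|\phi|$ by \eqref{eq:three}. So the leading terms on the left of \eqref{eq:euler} cancel, and the leading exponent of $\phi$ is $\kappa$.

Otherwise $N=n+1$ and $x_{n+1}$ is the only unbounded coordinate. If $\tau_j\ne0$ for some $j\in S$, the equation $F_j=0$ gives $|x_{n+1}|^\kappa=|t||x_{n+1}|^{\kappa-1}$, so $|\phi|=|t|^\kappa$. If $\tau_j=0$ for all $j\in S$, then $\omega_{n+1}=0$, while \eqref{eq:system} shows that $\omega_k=O(1)$ for $k\le n$. By \eqref{eq:sum}, the leading exponent of $\phi$ is $1$.
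\end{proof}

\subsection{Limit points and cells}

The following proposition is the reason why no regularity hypothesis is needed.

\begin{proposition}\label{prop:cells}
Let $p^0=(a,b,c^0,u^0)$ be a parameter with $a,b$ rational that is good for every $S$ with $\#S\le N$. For every cell $C$ of $h_1,\dots,h_M$ in $\cO$, there is such an $S$ for which the set $\cL_S$ associated with $p^0$ meets $\overline C\cap\cO$.
\end{proposition}

The proof uses a barrier function with two parameters $\delta$ and $\mu$. For $c\in\R^M$ with nonzero coordinates, let
$$\Pi(x,\delta)=\prod_{j=1}^M(c_j^2h_j^2-\delta^2g_j^2).$$
Let $\Sigma$ be the Zariski closure in $(\C^*)^N\times\C^N\times\C^2$ of the set of points $(x,v,\delta,\mu)$ such that
\begin{equation}\label{eq:Sigma}
\delta\,\Pi\ne0,\qquad v_k=y_k-\frac{\mu x_k}{e_k\Pi}\frac{\partial\Pi}{\partial x_k}\quad(1\le k\le N).
\end{equation}
It is irreducible of dimension $N+2$ and is defined over $\K_0(c)$. The equations in \eqref{eq:Sigma} say that $x$ is a critical point of $\Phi_v+\mu\log\Pi$.

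\begin{lemma}\label{lem:isotropic}
The variety $\Sigma_0=\Sigma\cap\{\delta=\mu=0\}$ has dimension at most $N$.
\end{lemma}

\begin{proof}
The regular $1$-form $\vartheta=\sum_k(v_k-y_k)\,dy_k/y_k$ satisfies, on $\Sigma$,
$$\vartheta=-\mu\frac{d\Pi}{\Pi}+\nu\frac{d\delta}{\delta},\qquad\text{where }\ \nu=\frac{\mu\delta}{\Pi}\frac{\partial\Pi}{\partial\delta}.$$
Suppose that $\Sigma_0$ has a component of dimension $N+1$. Let $\mathcal E$ be a divisor above it in the normalization of $\Sigma$. Near a general point of $\mathcal E$ there are analytic coordinates $\zeta_0,\dots,\zeta_{N+1}$ in which $\mathcal E=\{\zeta_0=0\}$, and in which $\Pi$ and $\delta$ are powers of $\zeta_0$ times units. For $\delta$ the exponent is positive.

Evaluate the identity on $\zeta_0\,\partial/\partial\zeta_0$. The values of $\vartheta$ and of $\mu\,d\Pi/\Pi$ are holomorphic and vanish on $\mathcal E$, and the value of $d\delta/\delta$ is a unit. So $\nu$ is holomorphic and vanishes on $\mathcal E$. Evaluating on $\partial/\partial\zeta_i$ for $i\ge1$ now shows that $\vartheta$ restricts to zero on $\mathcal E$. Hence so does $d\vartheta=\sum_kdv_k\wedge dy_k/y_k$. This is a symplectic form on $(\C^*)^N\times\C^N$, and $\mathcal E$ maps generically immersively to that space. Thus $\dim\mathcal E\le N$, a contradiction.
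\end{proof}

\begin{lemma}\label{lem:barrier}
Let $C$ be a cell in $\cO$. If $z$ is the only maximizer of $\Phi_u$ on $\overline C\cap\cO$, then $(z,u,0,0)\in\Sigma$.
\end{lemma}

\begin{proof}
Let $E$ be the set of indices $j$ with $h_j=0$ on $C$, and let $\mathbf B\subset\cO$ be a closed ball centered at $z$. The function
$$\Psi=\sum_{j\notin E}\log(c_j^2h_j^2)+\sum_{j\in E}\log g_j^2$$
is continuous from $\mathbf B$ to $[-\infty,\infty)$. On $\overline C\cap\mathbf B$ it is finite exactly at the points of $C$. Some point of $C\cap\mathbf B$ has a larger value of $\Phi_u$ than every point of $\overline C\cap\partial\mathbf B$. So, for all small $\mu>0$, the maximizers of $\Phi_u+\mu\Psi$ on $\overline C\cap\mathbf B$ form a nonempty compact set $Z\subset C$ in the interior of $\mathbf B$.

Fix such a $\mu$. Since $C$ is open in $\{h_j=0,\ j\in E\}$, there is a compact neighborhood $W\subset\mathbf B$ of $Z$ that meets this variety only in $C$, and on which $h_j\neq0$ for $j\notin E$. For small $\delta>0$, let $x_\delta$ maximize the function
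$$\Phi_u+\mu\sum_{j\notin E}\log(c_j^2h_j^2-\delta^2g_j^2)+\mu\sum_{j\in E}\log\big(g_j^2-c_j^2h_j^2/\delta^2\big)$$
on $W\cap\{|c_jh_j|\le\delta g_j,\ j\in E\}$. This function is at most $\Phi_u+\mu\Psi$, and it tends to $\Phi_u+\mu\Psi$ on $Z$ as $\delta\to0$. Hence all accumulation points of $x_\delta$ lie in $Z$. For small $\delta$, then, $x_\delta$ is interior to $W$ and $\Pi(x_\delta,\delta)\ne0$. The function differs from $\Phi_u+\mu\log|\Pi|$ by a constant, so $(x_\delta,u,\delta,\mu)\in\Sigma$. As $\mathbf B$, $\mu$ and $\delta$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cells}]
The function $\Phi_u$ tends to $-\infty$ outside the compact subsets of $\cO$, locally uniformly in $u$. So it attains its maximum on $\overline C\cap\cO$. This maximum is a convex function of $u$, and each maximizer gives a subgradient $(\log y_k)_k$. Hence the maximizer is unique for almost all $u$. Take such a $u$, with coordinates algebraically independent over $\K_0$, and let $z=z(u)$ be the maximizer. Take $c\in\R^M$ with coordinates algebraically independent over $\K_0(u,z)$.

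The coordinates of $u$ are algebraically independent over $\K_0(c)$. By Lemma \ref{lem:isotropic}, the set $\Sigma_0\cap\{v=u\}$ is therefore finite. On the other hand, $\Sigma\cap\{v=u,\ \mu=0\}$ is cut out of $\Sigma$ by $N+1$ equations and contains $(z,u,0,0)$ by Lemma \ref{lem:barrier}. It has positive dimension at that point. So there are points $(x^{(i)},u,\delta_i,0)\in\Sigma$ with $x^{(i)}\to z$, $\delta_i\to0$ and $\delta_i\ne0$.

No $g_j$ vanishes near $z$. So for large $i$, at most one of the two factors $\delta_ig_j\pm c_jh_j$ vanishes at $x^{(i)}$. Passing to a subsequence, we may assume that the vanishing factors are $\delta_ig_j+c_j'h_j$, $j\in S$, for a fixed set $S$ and a fixed vector $c'$ with $c_j'=\pm c_j$. If $S\neq\emptyset$, the critical values of the map $(h_j/g_j)_{j\in S}$ lie in a hypersurface defined over $\K_0$, by Sard's theorem. This hypersurface does not contain the line spanned by $(1/c_j')_{j\in S}$. Thus, for large $i$, the differentials of the vanishing factors are linearly independent at $x^{(i)}$. In particular $\#S\le N$.

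Approximate $(x^{(i)},u,\delta_i,0)$ by points satisfying \eqref{eq:Sigma}. There we have $d\Phi_v=-\mu\,d_x\Pi/\Pi$, and the terms that come from the other factors of $\Pi$ tend to zero. By the linear independence just proved, $d\Phi_u(x^{(i)})$ lies in the span of the differentials of the vanishing factors. So $x^{(i)}$ extends to a solution of \eqref{eq:system} for $S$, with $p=(a,b,c',u)$ and $t=1/\delta_i$.

For this $p$, the polynomial $\chi(p,t,\alpha\cdot x,\alpha)$ vanishes on each component of the solution set on which $t$ is not constant. The other components involve finitely many values of $t$. Hence $\chi(p,1/\delta_i,\alpha\cdot x^{(i)},\alpha)=0$ for large $i$, and in the limit
$$\chi^*\big((a,b,c',u),\alpha\cdot z(u),\alpha\big)=0\quad\text{identically in }\alpha .$$
Since $c'$ is algebraically independent over $\K_0(u,z)$, this identity remains true with $c^0$ in place of $c'$.

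Finally, let $u$ tend to $u^0$ through values as above. Along a subsequence $S$ is constant and $z(u)$ converges to a point $z^0\in\overline C\cap\cO$. Then $\chi^*(p^0,\alpha\cdot z^0,\alpha)=0$ identically, and $z^0\in\cL_S$ by \eqref{eq:member}.
\end{proof}

\section{Symbolic deformation algorithm}\label{sec:solver}

This section proves the following result.

\begin{proposition}\label{prop:solver}
Let $\eps>0$. Suppose that $a,b,c,\rho$ are rational and that $p$ is good for $S$. Given these data and the dense forms of $h_j$, $j\in S$, a geometric resolution of $\cL_S$ or of $\cL_S\cup\{0\}$, of degree at most $D$, can be computed with $O(D^{1+\eps})$ operations. The probability of error is $O(D^2/B)$. The implied constants depend only on $\eps$.
\end{proposition}

We fix a positive integer $r$. A quantity is \emph{small} if it is $O(D^{C/r})$, where $C$ is an absolute constant and the implied constant may depend on $r$. A computation is \emph{fast} if its cost is $D$ times a small quantity. It suffices to give a fast algorithm and then take $r\ge C/\eps$. Note that $2^N\le D$ and $e^n\le D$. In particular, every fixed polynomial in $n$, $\kappa$ and $\log D$ is small, even if its degree depends on $r$.

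\subsection{Multipoint evaluation}

The evaluation algorithm of \cite{KU11} works over finite rings. We need one that uses only ring operations in characteristic zero.

\begin{lemma}\label{lem:multipoint}
Let $R$ be a commutative $\Q$-algebra. A polynomial $P\in R[Z_1,\dots,Z_k]$ of degree less than $\beta$ in each variable can be evaluated at any $T$ points of $R^k$ by a division-free straight-line program, with rational constants, of length $2^{O(k)}\beta^{O(1)}(\beta^k+T)$.
\end{lemma}

\begin{proof}
Let $\delta=k\beta$ and $\Gamma=\{\nu\in\N_0^k:|\nu|\le\delta\}$, where $|\nu|$ is the sum of the coordinates. Since $\#\Gamma\ge\beta^k$, it suffices to treat a family of points $z_\nu$, $\nu\in\Gamma$, at cost $2^{O(k)}\beta^{k+O(1)}$. We call such a cost \emph{admissible}.

Let $R'=R[\theta]/(\theta^{\delta+1})$, and let $\cP_j$ be the module of polynomials over $R'$ of total degree at most $j$. For $j\le3\delta$ its rank is $2^{O(k)}\beta^k$. Evaluation on $\Gamma$ of elements of $\cP_{2\delta}$, and interpolation on $\Gamma$ by elements of $\cP_\delta$, have admissible cost. Indeed, the passage to the basis $\prod_l\binom{Z_l}{\mu_l}$, and from that basis to values, are triangular transformations performed one variable at a time, and the basis elements with $|\mu|>\delta$ vanish on $\Gamma$. The same method with $3\delta$ in place of $\delta$ computes products that lie in $\cP_{3\delta}$ at admissible cost.

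Put $z_\nu(\theta)=\nu+\theta(z_\nu-\nu)$. The polynomial $P(z_\nu(\theta))$ has degree at most $\delta$ in $\theta$, so its class in $R'$ determines $P(z_\nu)$. For $0\le i\le k$, let $\Gamma_i$ be the family whose $\nu$th point has the first $i$ coordinates of $z_\nu(\theta)$ and the last $k-i$ coordinates of $\nu$. We construct, by induction on $i$, a procedure $\mathrm{Ev}_i$ that evaluates elements of $\cP_{2\delta}$ on $\Gamma_i$. We already have $\mathrm{Ev}_0$, and $\mathrm{Ev}_k$ solves the problem.

Suppose $\mathrm{Ev}_i$ is available. As $\Gamma_i\equiv\Gamma$ modulo $\theta$, we can interpolate on $\Gamma_i$ by an element of $\cP_\delta$, one power of $\theta$ at a time, with $\delta+1$ calls to $\mathrm{Ev}_i$ and to interpolation on $\Gamma$. In this way we precompute:
\begin{itemize}
\item $\varphi\in\cP_\delta$ whose value at the $\nu$th point of $\Gamma_i$ is the $(i+1)$th coordinate of $z_\nu(\theta)$;
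\item for each $\mu\in\N_0^k$ with $|\mu|=k+1$, a polynomial $W_\mu\in\cP_\delta$ that agrees on $\Gamma_i$ with the monomial $Z^{\beta\mu}$, of degree $\delta+\beta$. There are at most $4^k$ such $\mu$.
\end{itemize}
A monomial $Z^\nu$ with $|\nu|>2\delta$ is divisible by some $Z^{\beta\mu}$, because $\sum_l\lfloor\nu_l/\beta\rfloor>k$. Given an element of $\cP_{3\delta}$, write its part of degree greater than $2\delta$ as $\sum_\mu Z^{\beta\mu}Q_\mu$ and replace it by $\sum_\mu W_\mu Q_\mu$. This preserves the values on $\Gamma_i$ and lowers the degree of that part by at least $\beta$. After $k$ rounds we reach $\cP_{2\delta}$, at admissible cost.

Now let $Q\in\cP_{2\delta}$. Its values on $\Gamma_{i+1}$ are the values of $Q(Z_1,\dots,Z_i,\varphi,Z_{i+2},\dots,Z_k)$ on $\Gamma_i$. Perform this substitution by Horner's rule in $Z_{i+1}$, reducing to $\cP_{2\delta}$ after each of the $2\delta$ multiplications, and apply $\mathrm{Ev}_i$ to the result. This defines $\mathrm{Ev}_{i+1}$. It makes a single call to $\mathrm{Ev}_i$, so the costs add up over $i$ and remain admissible. The precomputations then have admissible cost as well.
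\end{proof}

We apply this in algebras of the form
\begin{equation}\label{eq:algebra}
A=\prod_JA_J,\qquad A_J=\K[w_1,\dots,w_r]/\big(q_{J,1}(w_1),\dots,q_{J,r}(w_r)\big),\qquad\dim A\le D,
\end{equation}
where the $q_{J,g}$ are monic. Elements are written in the monomial bases. For small $\ell$, multiplication in $A[t]/(t^\ell)$ is fast, by Kronecker substitution and univariate division. The trace $\Tr:A\to\K$ is fast too, since the trace of a monomial of $A_J$ is a product of power sums of the $q_{J,g}$.

\begin{lemma}\label{lem:compose}
Let $\ell$ be small, $R=\K[t]/(t^\ell)$, $z_1,\dots,z_k\in A[t]/(t^\ell)$ and $P\in R[Z_1,\dots,Z_k]$. The computation of $P(z)$ is fast in each of the following cases:
\begin{enumerate}
\item[(a)] $k\le2r$ and $\deg_{Z_i}P<\delta_i$, where $\delta_1\cdots\delta_k=O(D)$;
\item[(b)] $k=n$ and $P$ has total degree less than $e$.
\end{enumerate}
In case (a), if a $\K$-linear form $\Omega$ on $A[t]/(t^\ell)$ has a fast straight-line program, then the computation of all the values $\Omega(z^\nu)$, $0\le\nu_i<\delta_i$, is fast.
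\end{lemma}

\begin{proof}
Suppose first that $P$ has degree less than $\beta$ in each variable, and that $2^k$, $\beta^r$ and $\beta^k/D$ are small. In each factor $A_J$, regard the $z_i$ as polynomials in $w$. Before reduction, $P(z)$ has degree less than $k\beta\deg q_{J,g}$ in $w_g$. We obtain it by evaluation and interpolation on a product grid with $(k\beta)^r\dim A_J$ points. Over all $J$, this requires the values of $P$ at no more than $(k\beta)^rD$ points of $R^k$. By Lemma \ref{lem:multipoint} the computation is fast.

We reduce to this situation by writing exponents in base $\beta$, that is, by using $z_i,z_i^\beta,z_i^{\beta^2},\dots$ as arguments. In case (a) take $\beta=\lceil D^{1/r^2}\rceil$. The number $k'$ of arguments is bounded in terms of $r$, and $\beta^{k'}=O(\beta^{2r}D)$. In case (b), if $e\le2^{r^3}$, then $P$ has at most $(n+1)^e$ terms. This number is small, and we evaluate term by term. Otherwise take $\beta=\lceil e^{1/r^2}\rceil$ and $k'=r^2n$ arguments. Then $2^{k'}\le e^{n/r}\le D^{1/r}$, $\beta^r\le2^re^{1/r}$ and $\beta^{k'}\le2^{k'}e^n$, as required.

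For the last assertion, the $\Omega(z^\nu)$ are the partial derivatives of $\Omega(P(z))$ with respect to the coefficients of $P\in\K[Z]$. Apply \cite{BS83}.
\end{proof}

\subsection{Short expansions}

From now on $A$ is the algebra of the initial solutions,
$$A=\prod_JA_J,\qquad A_J=\K[x]/\big(x_k^{e_k}-y_k(J):1\le k\le N\big),\qquad\dim A=D,$$
with $J$ as in Lemma \ref{lem:start}. To put it in the form \eqref{eq:algebra}, split $\{1,\dots,N\}$ into groups $G_1,\dots,G_r$ of size at most $\lceil N/r\rceil$, and put $E_g=\prod_{k\in G_g}e_k$. If $G_g=\{k\}$, let $w_g=x_k$. If $G_g$ is empty, let $w_g=0$. Otherwise, let $w_g$ be a random linear form in the variables of the group. In this last case $N>r$, so $E_g\le e^{4n/r}$ is small. Except with probability $D^2/B$, the form $w_g$ generates the subalgebra of its group in every $A_J$. Linear algebra in dimension $E_g$ then gives its minimal polynomial $q_{J,g}$ and the $x_k$, $k\in G_g$, as polynomials in $w_g$. All this is fast.

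The Hensel lifts form one solution of \eqref{eq:system} in $A[[t]]$. Substituting it, each element $h$ of $\cR=\K[t,t^{-1},x]$ acquires an \emph{expansion} in $A((t))$. The \emph{pole order} of $h$ is that of its expansion at $t=0$. The \emph{growth} $\gr h$ is the least $\sigma$ such that $|h|\le|t|^\sigma$ at infinity on all branches. Lemma \ref{lem:bounds}(a) gives $\gr y_k\le\kappa$, and so $\gr x_k\le1$.

For small $\ell$, the computation of the expansions of the $x_k$ modulo $t^\ell$ is fast. Indeed, we lift one power of $t$ at a time. Each step evaluates the equations \eqref{eq:system}, using Lemma \ref{lem:compose}(b) for the $h_j$ and their derivatives and repeated squaring for the powers of single variables. It then multiplies by the inverse of the Jacobian matrix at $t=0$. On $A_J$, that Jacobian matrix is an invertible rational matrix times a diagonal matrix with entries $e_kx_k^{e_k-1}$ and $1$. The inverse of $x_k^{e_k-1}$ is $x_k/y_k(J)$.

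The next lemma extends any function on the initial solutions to a polynomial of small growth.

\begin{lemma}\label{lem:interp}
There are a small integer $\Delta$ and a map $\iota:A\to\K[x]$ such that, for every $f\in A$, the expansion of $\iota(f)$ has constant term $f$, and $\gr\iota(f)\le\Delta$. For small $\ell$, the computation of this expansion modulo $t^\ell$ from $f$ is fast.
\end{lemma}

\begin{proof}
Let $L_g\in\Q[T]$ have degree less than $2N$, take the value $2^i$ at $-\rho_i$ for $i\in G_g$, and vanish at the other $-\rho_i$ and on $S$. Let $\zeta_g$ be the sum of the values of $L_g$ at the roots of $Y$. By Newton's identities, $\zeta_g$ is a polynomial in $y$ of degree less than $2N$, with a division-free straight-line program of length $N^{O(1)}$. By Lemma \ref{lem:start}, its image in $A_J$ is the integer $\sum_{i\in J\cap G_g}2^i$, which determines $J\cap G_g$. The number of such integers is at most $2^{\#G_g}$, which is small.

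The \emph{profile} of $J$ is the list $(\#(J\cap G_g))_g$. There are at most $(N+1)^r$ profiles. As $J$ ranges over the sets with a given profile, the values of $(\zeta_1,\dots,\zeta_r)$ range bijectively over a product grid $Z_1\times\dots\times Z_r$. Interpolation on this grid gives a polynomial $P(\zeta,w)$, of degree less than $\#Z_g$ in $\zeta_g$ and less than $E_g$ in $w_g$, whose image in $A_J$ is the component of $f$ for all these $J$. The product of these degree bounds is at most $D$. Let $I_g$ be the univariate polynomial of degree less than $2^{\#G_g}$ that equals $1$ on $Z_g$ and $0$ at the other subset sums of $\{2^i:i\in G_g\}$. Define $\iota(f)$ as the sum over the profiles of $P(\zeta,w)\prod_gI_g(\zeta_g)$.

Its image in $A$ is $f$. We have $\gr\zeta_g\le2N\kappa$, and $\iota(f)$ has small degree in $\zeta_g$. For $\nu<E_g$, the growth of $w_g^\nu$ is at most $\kappa$ if $\#G_g\le1$, and at most the small number $E_g$ otherwise. These estimates give $\Delta$. The expansion is computed by Lemma \ref{lem:compose}(a).
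\end{proof}

Let
$$\cB=\{h\in\cR:\gr h\le0\},\qquad\cI=\{h\in\cR:\gr h<-\kappa\},\qquad\Delta_1=\Delta+\kappa .$$
Then $\cB$ is a ring and $\cI$ is an ideal of it. An element of $\cB$ has a limit at infinity on each branch, which depends only on its class modulo $\cI$.

\begin{lemma}\label{lem:reduce}
Let $h\in\cB$ have small pole order, and let its expansion be known modulo $t^\ell$, with $\ell\ge1$ small.
\begin{enumerate}
\item[(a)] There is $\tilde h\equiv h\pmod\cI$ of pole order at most $\Delta_1$ whose expansion modulo $t^\ell$ has a fast computation.
\item[(b)] The sum of the limits of $h$ over all branches is the trace of the coefficient of $t^0$ in its expansion.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) While the expansion begins with a term $ft^{-j}$ with $j>\Delta_1$, subtract $t^{-j}\iota(f)$. This lowers the pole order, and $\gr(t^{-j}\iota(f))\le\Delta-j<-\kappa$. The number of steps is small, and each is fast by Lemma \ref{lem:interp}.

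(b) The sum of the values of $h$ on the branches lies in $\C[t,t^{-1}]$, because the $x_k$ are integral over $\C[t]$. It is bounded at infinity, so its limit there is its coefficient of $t^0$. This Laurent polynomial is the trace of the expansion of $h$.
\end{proof}

\subsection{A geometric resolution}

\begin{proof}[Proof of Proposition \ref{prop:solver}]
We compute in $\cB/\cI$. A class is stored as the truncated expansion of a representative of pole order at most $\Delta_1$. A polynomial of total degree $\nu$ in such representatives has pole order at most $\nu\Delta_1$, and computing it loses at most $\nu\Delta_1$ orders of precision. To apply Lemma \ref{lem:compose}, we multiply the arguments by $t^{\Delta_1}$ and the coefficients by the compensating powers of $t$. The following operations on classes are fast, and each loses a small amount of precision.
\begin{enumerate}
\item[(i)] \emph{Multiplication.} Multiply the expansions and apply Lemma \ref{lem:reduce}(a).
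\item[(ii)] \emph{Computation of $Q(\psi)$, for $Q\in\K[U]$ of degree at most $D$.} Let $\beta$ be the least power of $2$ with $\beta^r>D$. It is small, and $\beta^r\le2^rD$. Compute the classes $\psi_i=\psi^{\beta^i}$, $0\le i<r$, by $O(\log D)$ squarings as in (i). Writing exponents in base $\beta$ expresses $Q(\psi)$ as a polynomial in the $\psi_i$, of degree less than $\beta$ in each. Apply Lemmas \ref{lem:compose}(a) and \ref{lem:reduce}(a).
\item[(iii)] \emph{Computation of the sums $\sum_\xi\lim(\psi'\psi^\nu)(\xi)$, $0\le\nu\le D$.} Compute the $\psi_i$ as in (ii). By Lemma \ref{lem:reduce}(b), the sums are the values, on the monomials in the $\psi_i$, of the linear form that sends $h$ to the trace of the coefficient of $t^0$ in $\psi'h$. Apply the last assertion of Lemma \ref{lem:compose}.
\end{enumerate}
The algorithm below performs $O(n+\log D)$ such operations. A small initial precision is therefore enough.

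\medskip
\noindent\textsc{First step:} Compute the algebra $A$ and the expansions of the $x_k$ to this precision.

\medskip
\noindent\textsc{Second step:} Compute $\theta\in\cB$ that tends to $1$ on the bounded branches and satisfies $|\theta|<|t|^{-\kappa}$ on the unbounded ones. These properties depend only on the class of $\theta$.

Start with $\theta=1$, and do the following first for $\sigma=\kappa$ and then for $\sigma=1$. At the start of each round, $|\theta|<|t|^{-\kappa}$ on the branches with $|\phi|>|t|^\sigma$, and $\theta$ tends to $1$ on the others. Since $\gr\phi\le\kappa$, the element $\psi=\theta\phi/t^\sigma$ lies in $\cB$. Its limit is nonzero exactly on the branches with $|\phi|=|t|^\sigma$. Reduce it by Lemma \ref{lem:reduce}(a). By (iii) and Newton's identities, compute
$$\prod_\xi\big(U-\lim\psi(\xi)\big)=U^jQ(U),\qquad Q(0)\ne0 .$$
By (ii), compute $\psi'=Q(\psi)/Q(0)$. It tends to $0$ on the branches with $|\phi|=|t|^\sigma$ and to $1$ on all the others. Each branch is defined over an extension of $\C((1/t))$ of degree at most $D$, so $|\psi'|\le|t|^{-1/D}$ wherever $\psi'$ tends to $0$. Replace $\theta$ by $\theta(\psi')^\nu$, where $\nu$ is the least power of $2$ greater than $\kappa D$, computing the power by repeated squaring.

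Now $|\theta|<|t|^{-\kappa}$ on the branches with $|\phi|\ge|t|^\sigma$, and $\theta$ tends to $1$ on the others. By Proposition \ref{prop:slopes}, the condition for the second round holds, and after that round $\theta$ has the required properties.

\medskip
\noindent\textsc{Third step:} The elements $\tilde x_k=\theta x_k$ lie in $\cB$. They have the same limits as the $x_k$ on the bounded branches, and limit $0$ on the others. Reduce them, choose $\alpha$ at random, and apply (iii) with $\psi=\alpha\cdot\tilde x$ and $\psi'=1,\tilde x_1,\dots,\tilde x_N$. Lemma \ref{lem:rur} gives the geometric resolution.

\medskip
All three steps are fast. The only random choices are those of the $w_g$ and of $\alpha$, and they fail with probability $O(D^2/B)$.
\end{proof}

\section{Main algorithms}\label{sec:main}

\subsection{Closures of the cells}\label{sec:closure}

Consider the $n$ standard basis vectors of $\R^n$ and the opposite of their sum. Let $V_0,\dots,V_n$ be the invertible matrices whose columns are $n$ of these $n+1$ vectors. The cones $V_i\R_{\ge0}^n$ cover $\R^n$. For $0\le i\le n$, put
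$$\pi_i=V_i\Big(\frac{X_0}{X_n}-1,\dots,\frac{X_{n-1}}{X_n}-1\Big)^{t},\qquad H_{ij}=X_n^{\bar d}\,f_j(\pi_i).$$
The $H_{ij}$ are forms of degree $\bar d$. Given $a,b$ with positive coordinates, substitute $X_0=1-\sum_kb_kx_k$ and $X_k=a_kx_k$. Then $\pi_i$ becomes a continuous map $\cO\to\R^n$, and the polynomial $h_j$ associated with $H_{ij}$ is $(a_nx_n)^{\bar d}f_j\circ\pi_i$. Moreover
\begin{equation}\label{eq:cover}
V_i\R_{\ge0}^n\subset\pi_i(\cO).
\end{equation}
Indeed, for $w\in\R^n_{\ge0}$, take $X$ to be the positive multiple of $(w_1+1,\dots,w_n+1,1)$ that satisfies $X_0+\sum_kb_kX_k/a_k=1$.

\begin{algor}\label{alg:main}\upshape\ \\
\emph{Input:} $f_1,\dots,f_m\in\K[x_1,\dots,x_n]$ of degrees at most $d$.\\
\emph{Output:} Geometric resolutions of finite sets whose union meets the closure of every cell.\\
\emph{Procedure:} Set $N=n$ and $M=m$.
\begin{enumerate}
\item Draw $a_k,b_k,c_j,\nu_k$ from $\{1,\dots,B\}$. Put $\rho_k=k+\nu_k/(B+1)$ and define $u$ by \eqref{eq:rho}.
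\item For $0\le i\le n$, compute the dense forms of the polynomials $h_1,\dots,h_m$ associated with $H_{i1},\dots,H_{im}$. Then, for every $S\subset\{1,\dots,m\}$ with $\#S\le n$:
\begin{enumerate}
\item compute a geometric resolution of $\cL_S$ or $\cL_S\cup\{0\}$ by Proposition \ref{prop:solver};
\item discard the points with $x_n=0$, and output a geometric resolution of the image of the remaining points under $\pi_i$.
\end{enumerate}
\end{enumerate}
\end{algor}

\begin{theorem}\label{thm:closure}
Let $\eps>0$. For a suitable $B$ with $O(n\log(m(d+1)))$ bits, Algorithm \ref{alg:main} is correct with probability at least $3/4$, and it performs $O\big(\binom{m+n}n(d+1)^{(1+\eps)n}\big)$ operations. The resolution associated with a set of $s$ indices has degree at most $8\binom ns(d+1)^n$.
\end{theorem}

\begin{proof}
The forms $H_{ij}$ do not depend on the random choices, and the polynomial map $\rho\mapsto u$ is dominant of degree $N$. By the remark after Definition \ref{def:good} and the Schwartz--Zippel lemma, $p$ fails to be good for a given pair $(i,S)$ with probability $D^{O(1)}/B$. The same bound holds for the random linear forms. There are at most $(n+1)(m+1)^n$ pairs, so a value of $B$ of the stated size suffices.

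Assume that all choices succeed, and let $C$ be a cell. By \eqref{eq:cover}, for some $i$ there is a point of $\cO$ that $\pi_i$ maps into $C$. Let $C'$ be the cell of $h_1,\dots,h_m$ in $\cO$ that contains it. Since $h_j$ and $f_j\circ\pi_i$ have the same sign on $\cO$, we have $\pi_i(C')\subset C$. By Proposition \ref{prop:cells}, some $\cL_S$ contains a point $z\in\overline{C'}\cap\cO$. Then $\pi_i(z)$ belongs to $\overline C$ and to the output.

We turn to the cost. The polynomial $h_j$ is obtained from the homogenization of $f_j$ by an invertible linear change of variables and dehomogenization. Such a change is a product of $O(n^2)$ elementary ones, each of which amounts to univariate Taylor shifts. So all the dense forms cost $m\,\widetilde O(e^n)$ operations.

Step 2(a) is fast. In Step 2(b), a gcd removes the points with $x_n=0$. The coordinates of $\pi_i$ then become elements of an algebra $\K[U]/(q)$ of the form \eqref{eq:algebra}. The sums required by Lemma \ref{lem:rur} for a random linear form are traces in this algebra. They are obtained from the last assertion of Lemma \ref{lem:compose} with $\ell=1$, by writing exponents in base $\beta$ as in operation (iii). So this step is fast as well.

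By \eqref{eq:e}, we have $D\le8\binom ns(d+1)^n$. For any $\eps'>0$, the total cost is therefore
$$O\Big((n+1)\sum_{s=0}^n\binom ms\Big(\binom ns(d+1)^n\Big)^{1+\eps'}\Big).$$
Take $\eps'=\eps/3$, and use $\binom ns\le(d+1)^n$ and $\sum_s\binom ms\binom ns=\binom{m+n}n$.
\end{proof}

\subsection{Points inside the cells}\label{sec:inside}

We call $\eta>0$ a \emph{threshold} if every cell contains a point at which each $f_j$ is either zero or greater than $\eta$ in absolute value.

\begin{proposition}\label{prop:threshold}
A threshold $\eta\in\K$ can be computed by a probabilistic algorithm with $O\big(\binom{3m+n+1}{n+1}(d+1)^{(1+\eps)n}\big)$ operations. If the coefficients are integers, $O(m(d+1)^n)$ operations suffice.
\end{proposition}

\begin{proof}
Take $N=n+1$ and $M=3m$. For each $i$, use the polynomials $H_{ij}$ and $H_{ij}\pm X_{n+1}^{\kappa-1}$, $1\le j\le m$. Draw a parameter as in Algorithm \ref{alg:main}, and apply Proposition \ref{prop:solver} to all $S$ with $\#S\le n+1$. Here $D\le8(n+1)\binom{n+1}s(d+1)^n$, so the cost and the probability of error are estimated as in Theorem \ref{thm:closure}.

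Let $\vartheta=(a_{n+1}x_{n+1})^{\kappa-1}/(a_nx_n)^{\bar d}$, which is positive on $\cO$. Up to a positive factor, the $3m$ polynomials are $f_j\circ\pi_i$ and $f_j\circ\pi_i\pm\vartheta$, where $\pi_i$ ignores $x_{n+1}$. Let $C$ be a cell of $f_1,\dots,f_m$. Choose $i$ and a point of $\cO$ that $\pi_i$ maps into $C$, with $x_{n+1}$ so small that $\vartheta<|f_j\circ\pi_i|$ there for every $f_j$ not vanishing on $C$. Let $C'$ be the cell in $\cO$ of the $3m$ polynomials that contains this point. On $\overline{C'}\cap\cO$, these $f_j$ satisfy $|f_j\circ\pi_i|\ge\vartheta>0$, and the other $f_j\circ\pi_i$ vanish. As this set is connected, $\pi_i$ maps it into $C$. By Proposition \ref{prop:cells}, it contains a point of some $\cL_S$.

So any positive number below all the values $|\vartheta(z)|$, for the computed points with $z_nz_{n+1}\neq0$, is a threshold. In each resolution, discard the other points and write $1/\vartheta$ as a polynomial $\sum_lv_lU^l$ modulo $q=\sum_lq_lU^l$. By Cauchy's bound, $|1/\vartheta|\le\sum_l|v_l|\big(\sum_{l'}|q_{l'}|\big)^l$ at the roots of $q$. Let $1/\eta$ be one plus the largest of these bounds. This takes quasi-linear time for each resolution.

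Suppose now that the coefficients are integers. We use the following bound of Basu and Roy \cite{BR10}. For $l$ integer polynomials in $k$ variables, of degree at most $d'\ge2$ and with coefficients of at most $\tau$ bits, a ball of radius $2^{(\tau+\log l)(d')^{O(k)}}$ about the origin meets every connected component of the realization of every closed sign condition. Given a cell $C$, introduce a variable $Z\ge0$ and impose $f_j=0$, $Zf_j\ge1$ or $Zf_j\le-1$ according to the sign of $f_j$ on $C$. Some component of this set projects into $C$, and it has a point in the ball. Let $H$ be $m+2$ plus the sum of the squares of all the coefficients. It follows that $H^{-2^l}$ is a threshold for an explicit $l=O(n\log(d+1))$. It is computed by $l$ squarings.
\end{proof}

\begin{theorem}\label{thm:inside}
Let $\eps>0$. There is a probabilistic algorithm that computes geometric resolutions of a finite set meeting every cell of arbitrary polynomials $f_1,\dots,f_m\in\K[x_1,\dots,x_n]$ of degrees at most $d$, with $O\big(\binom{3m+n+1}{n+1}(d+1)^{(1+\eps)n}\big)$ operations. For integer coefficients, $O\big(\binom{3m+n}{n}(d+1)^{(1+\eps)n}\big)$ operations suffice.
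\end{theorem}

\begin{proof}
Compute a threshold $\eta$, and run Algorithm \ref{alg:main} on the $3m$ polynomials $f_j$, $f_j+\eta$ and $f_j-\eta$. In a cell $C$ of the original family, take a point as in the definition of a threshold, and let $C'$ be its cell for the new family. On $\overline{C'}$, each $f_j$ either vanishes or keeps its sign with $|f_j|\ge\eta$. Hence $\overline{C'}\subset C$. The result follows from Theorem \ref{thm:closure} and Proposition \ref{prop:threshold}.
\end{proof}

\subsection{Feasible sign conditions}

The feasible sign conditions are those taken at the real points of the output of Theorem \ref{thm:inside}.

\begin{theorem}\label{thm:list}
Let $\eps>0$. There is a probabilistic algorithm that lists all feasible sign conditions over arbitrary polynomials $f_1,\dots,f_m\in\K[x_1,\dots,x_n]$ of degrees at most $d$, with
$$O\Big(m(d+1)^{(1+\eps)n}\sum_{s=0}^n\binom{3m}s\binom ns\min\Big\{\binom ns(d+1)^n,\ 3^m\Big\}\Big)$$
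operations. For fixed $m$, this is $O\big((d+1)^{(1+2\eps)n}\big)$.
\end{theorem}

\begin{proof}
Since $\binom{3m+n+1}{n+1}\le(3m+1)\binom{3m+n}n$, the cost of Theorem \ref{thm:inside} is within the bound. For each $s$, its output has at most $(n+1)\binom{3m}s$ resolutions, each of degree $\delta\le8\binom ns(d+1)^n$. For each of them, compute the polynomials $f_j(v_1,\dots,v_n)$ modulo $q$ by Lemma \ref{lem:compose}(b).

By \cite[Corollary 1]{Perrucci11}, the sign conditions that $m$ univariate polynomials of degree at most $\delta$ take at the real roots of $q$ can be listed with $\widetilde O(m\delta^2)$ operations. Alternatively, compute the $3^m$ Tarski queries of their products with exponents $0,1,2$, each with $\widetilde O(\delta)$ operations \cite{LR01}. Then solve a linear system whose matrix is the $m$th Kronecker power of a fixed $3\times3$ matrix \cite[Chapter 10]{BPR}, with $O(m3^m)$ operations. Taking the cheaper method gives the bound.
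\end{proof}

\end{document}
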